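\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\EH}{\mathcal E_H}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Balanced spheres in black hole spacetimes]
{Balanced Spheres in Dynamical Black Hole Spacetimes:
A Monotone Hawking Energy from the Horizon to Null Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

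\begin{document}

\begin{abstract}
We construct an analogue of the Misner--Sharp mass for black holes
without symmetry. Every spacetime close to Schwarzschild, with smooth
future null infinity, carries a canonical two-parameter foliation by
spacelike spheres, which we call balanced. The foliation starts inside
the black hole and reaches null infinity. Gravitational radiation is
allowed, and no decay in time is assumed.

A leaf with Hawking energy $\EH$ and area radius $R$ is trapped if and
only if $2\EH>R$. Under the dominant energy condition, the Hawking energy
of an untrapped or marginally trapped leaf has nonnegative first
variation in \emph{every} outward achronal direction. At null infinity it
converges to the Bondi rest mass. A single flux formula thus gives the
area law of the apparent horizon, Bondi mass loss, and an exact
expression for the deficit in the Penrose inequality, with Schwarzschild
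rigidity.

We also prove that area-constrained Willmore spheres, critical in all
constant-angle directions at once, foliate bounded ranges of radii, and
that gravitational recoil obstructs their continuation to null infinity.
For positive cosmological constant, the balanced foliation exists for all
future time in the development of all vacuum data close to
Schwarzschild--de Sitter.
\end{abstract}
\maketitle

\section{Introduction and Results}

The Hawking energy \cite{Haw} of a spacelike sphere $\Sigma$, with mean
curvature vector $\vec H$ and area $4\pi R^2$, is
\[
\EH(\Sigma)=\frac R2\left(1-\frac1{16\pi}\int_\Sigma|\vec H|^2\,d\mu\right).
\]
On the orbits of a spherically symmetric spacetime it is the
Misner--Sharp mass \cite{MS}, and there it behaves as one expects of an
energy \cite{Hay}. The inequality $2\EH>R$ detects trapping. Under the
dominant energy condition, $\EH$ is nondecreasing in all outward
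spacelike and null directions in the untrapped region. Its limit at null
infinity is the Bondi mass. Much of the theory of spherical collapse rests
on these facts. They fail for general spheres, and a basic problem is to
find surfaces that can replace the orbits when there is no symmetry.

Most known monotonicity results concern one-parameter families. In time
symmetry there is inverse mean curvature flow \cite{Ger,HI}. Its
spacetime versions were studied by Bray, Hayward, Mars and Simon
\cite{BHMS} and by Bray and Jauregui \cite{BJ}, who introduced time-flat
surfaces. On a null hypersurface, Christodoulou and Sauter \cite{Sau} used
foliations with constant mass aspect function; see also Le \cite{Le} and
the quasi-round marginally trapped surfaces of Roesch \cite{Roe}. Such
foliations need not become round at infinity, and then the limiting
energy need not be a Bondi energy. To prove the Penrose inequality near
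Schwarzschild, Alexakis \cite{Ale} overcame the corresponding difficulty
by deforming the null hypersurface. The GCM spheres of Klainerman and
Szeftel \cite{KS} are defined by elliptic equations in codimension two,
one of which involves the mass aspect. They are constructed in the far
region and serve as a gauge, which also fixes a foliation of null infinity
\cite{KSW}.

A second approach is variational. Lamm, Metzger and Schulze \cite{LMS}
foliated asymptotically Schwarzschild Riemannian ends by area-constrained
Willmore spheres and proved monotonicity along the foliation; see
\cite{EK} for further results and \cite{PDf} for initial data sets.
Pe\~nuela D\'iaz \cite{PD} recently developed the Lorentzian theory. He
proved positivity, rigidity and infinitesimal monotonicity for surfaces
that are critical in suitable normal directions. His paper, which is our
starting point, gives symmetric examples of surfaces satisfying its
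hypotheses, but no general existence theorem for them.

Here we solve the problem for perturbations of a Schwarzschild black hole.
We foliate the spacetime itself, across the horizon and up to null
infinity, by spheres on which the Hawking energy has all three properties
listed above. We know of no earlier foliation with these properties for
radiating black holes without symmetry. We also construct the Willmore
surfaces of \cite{PD} in these spacetimes, and show why their equation has
to be changed in order to reach null infinity.

\subsection{Main definitions and results}

Let $(\Sigma,h)$ be a spacelike sphere with Gauss curvature $K$ in a
time-oriented spacetime $(M^4,g)$. A \emph{null frame} is a pair of
future null normals with $\langle\ell,k\rangle=-2$. We take $\ell$ to be
the outgoing one. The frame has expansions $\theta_\ell,\theta_k$ and
connection form $s=-\frac12\langle k,\nabla\ell\rangle$. The boost
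$(e^\zeta\ell,e^{-\zeta}k)$ changes $s$ to $s+d\zeta$. Hence there is a
frame with $\dv_hs=0$, unique up to a constant boost, which we call a
\emph{Coulomb frame}. By Gauss--Bonnet, the equation
\begin{equation}\label{eq:phi}
\Delta_h\varphi=K-\tfrac14|\vec H|^2-c,\qquad c:=\frac{2\EH}{R^3},
\end{equation}
has a solution, unique up to a constant.

\begin{definition}[Balanced sphere]
The sphere $\Sigma$ is \emph{balanced} if, in a Coulomb frame, the
functions $e^{-\varphi}\theta_\ell$ and $e^{-\varphi}\theta_k$ are
constant.
\end{definition}

If $\vec H$ is spacelike, this means that $\Sigma$ is time-flat and
$K-\frac14|\vec H|^2-\Delta_h\log|\vec H|$ is constant. Equivalently, the
constant mass aspect condition of \cite{Sau} holds for both null
directions. The form chosen here remains regular when an expansion
vanishes. We call a variation \emph{outward achronal} if its normal
velocity is $a\ell+bk$ with $a\geq0\geq b$ everywhere on $\Sigma$.

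Next we describe the spacetimes. Fix $m>0$, $x_*>1/(2m)$ and a closed
interval $I\subset\mathbb R$, possibly unbounded. Let $\sigma$ be the unit
round metric on $\mathbb S^2\subset\mathbb R^3$, and set
\[
\overline M=\{(t,y,\omega):\operatorname{dist}(t,I)<1,\ 0\leq y<2x_*,\
\omega\in\mathbb S^2\},
\]
$M=\{y>0\}$ and $\scri=\{y=0\}$. With $r=1/y$ and $N=1-2m/r$, we write the
Schwarzschild metric as
\begin{equation}\label{eq:gm}
g_m=-N\,dt^2+2p\,dt\,dr+\frac{1-p^2}{N}\,dr^2+r^2\sigma .
\end{equation}
Here $p(r)$ is a fixed smooth monotone function, equal to $1$ for
$r\leq3m$ and to $-1$ for $r\geq4m$. Thus $t$ is advanced time near the
black hole and retarded time far from it.

\begin{definition}[Perturbed black hole]\label{def:close}
A metric $g$ on $M$ is \emph{$\eps$-close to Schwarzschild} if
$\tilde g=y^2g$ extends smoothly to $\overline M$, if
$\|\tilde g-y^2g_m\|_{C^{20}}\leq\eps$ with respect to
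$dt^2+dy^2+\sigma$, and if near $\scri$ it has the Bondi--Sachs form
\begin{gather}
\tilde g=e^{2\eta}(2\,dt\,dy-y^2F\,dt^2)
+\gamma_{ij}(d\omega^i-U^idt)(d\omega^j-U^jdt),\label{eq:BS}\\
\det\gamma=\det\sigma,\qquad \gamma=\sigma+yC+O(y^2),\qquad
\eta=O(y^2),\notag\\
U=-\tfrac12y^2\dv C+O(y^3),\qquad F=1-2y\,\mathsf m+O(y^2).\notag
\end{gather}
\end{definition}

The shear $C$ and the mass aspect $\mathsf m$ depend on $(t,\omega)$. No
field equations are imposed beyond these standard expansions, and the
news $\partial_tC$ need not vanish or decay. Our main results are the
following.

\medskip\noindent\textbf{Theorem \ref{thm:exist}} (The balanced
foliation). \emph{If $g$ is $\eps$-close to Schwarzschild and $\eps$ is
small, then there is a smooth foliation by balanced spheres
$\Sigma_{\tau,x}$, $(\tau,x)\in I\times(0,x_*]$, which is $O(\eps)$-close
to the foliation by the spheres $\{t=\tau,\ y=x\}$. Its leaves are the
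only balanced spheres near these. As $x\to0$, they converge to cuts
$\Sigma_{\tau,0}$ that foliate null infinity.}

\medskip\noindent\textbf{Theorem \ref{thm:energy}} (Misner--Sharp
properties). \emph{A leaf is untrapped, marginally trapped or trapped
according as $2\EH<R$, $2\EH=R$ or $2\EH>R$. As $x\to0$, the energy
$\EH(\Sigma_{\tau,x})$ tends to the Bondi rest mass $M_B(\tau)$ of
$\Sigma_{\tau,0}$. Under the dominant energy condition,
\[
\delta_V\EH\geq0
\]
for every outward achronal variation $V$ of every leaf with $2\EH\leq R$.
In that case the area of the marginally trapped leaves is nondecreasing
in $\tau$, and $M_B(\tau)$ is nonincreasing.}

\medskip
Monotonicity comes from an exact first law, Proposition~\ref{prop:law}.
In Corollary~\ref{cor:penrose} we integrate it from the horizon to
$\scri$. This expresses the deficit in the Penrose inequality as a
nonnegative flux, which vanishes only for Schwarzschild data. We do not
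claim the inequality itself as new. Related versions are proved in
\cite{Ale,Ell}, and a general proof has been announced in \cite{OAI}.

\medskip\noindent\textbf{The main difficulty.}
Far from the black hole, the equations almost fail to locate the center of
the sphere. In the normalization of Section~\ref{sec:exist}, a translation
of a sphere of radius $1/x$ changes them only at order $m^2x^3$. The
radiation has size $\eps x$ in the metric, and this is much larger as
$x\to0$. We show that the translational part of the equations vanishes to
order $x^3$ for every metric in Definition~\ref{def:close}. One power of
$x$ comes from the Kazdan--Warner identity for the metric $e^{2\varphi}h$,
one from $\varphi=O(x)$, and one from a divergence structure at $\scri$.
The use of this identity to control first spherical harmonics has
precedents in \cite{NT,KS}.

\medskip\noindent\textbf{Willmore surfaces.}
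Theorem~\ref{thm:willmore} foliates any given bounded range of exterior
radii, for small $\eps$, by spheres that are area-constrained Willmore in
every constant-angle direction. Proposition~\ref{prop:recoil} shows that
such spheres can reach $\scri$ near the symmetric ones only if the
radiated momentum is small compared with the radiated energy.

\medskip\noindent\textbf{Scope.}
The results are perturbative. For zero cosmological constant, the
closeness to Schwarzschild and the smoothness of $\scri$ are hypotheses on
the spacetime, which we do not derive from initial data. For positive
cosmological constant, the corresponding hypothesis follows from the
stability theorem of Hintz and Vasy \cite{HV}; see
Corollary~\ref{cor:HV}.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:setup} contains the first law and the linearized
equations. Section~\ref{sec:graphs} describes spheres near $\scri$, using
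a computation given in Appendix~\ref{app}. We construct the foliation in
Section~\ref{sec:exist} and study its energy in Section~\ref{sec:energy}.
Section~\ref{sec:willmore} concerns Willmore surfaces, and
Section~\ref{sec:dS} a positive cosmological constant.

\section{Geometric Setup}\label{sec:setup}

\subsection{Variation formulas}
Our sign conventions are those of \cite{PD}. For a normal field $n$ we put
$\chi_n(X,Y)=\langle\nabla_Xn,Y\rangle$ and
$\theta_n=\tr_h\chi_n=\langle\vec H,n\rangle$, so that
$|\vec H|^2=-\theta_\ell\theta_k$. The dominant energy condition means
that $\Ein(X,Y)\geq0$ for all future causal $X,Y$.

Let $V=a\ell+bk$ be a normal variation and
$\kappa=-\frac12\langle k,\nabla_V\ell\rangle$. We use the standard
formulas \cite[Section~2.2]{PD}
\begin{equation}\label{eq:vartheta}
\begin{aligned}
\delta_V\theta_\ell={}&2\Delta_hb-4s(\nabla^hb)
-b\big(2\dv_hs-2|s|^2+\theta_\ell\theta_k+2K-\Ein(\ell,k)\big)\\
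&-a\big(\tfrac12\theta_\ell^2+|\mathring\chi_\ell|^2+\Ein(\ell,\ell)\big)
+\kappa\theta_\ell
\end{aligned}
\end{equation}
and $\delta_V\int_\Sigma|\vec H|^2d\mu=-\int_\Sigma(aW_\ell+bW_k)\,d\mu$,
where
\begin{equation}\label{eq:W}
\begin{aligned}
W_\ell={}&2\Delta_h\theta_\ell-4s(\nabla^h\theta_\ell)
+\theta_\ell\big(2|s|^2-2\dv_hs-2K+\tfrac12|\vec H|^2+\Ein(\ell,k)\big)\\
&-\theta_k\big(|\mathring\chi_\ell|^2+\Ein(\ell,\ell)\big).
\end{aligned}
\end{equation}
The formulas for $\delta_V\theta_k$ and $W_k$ follow by exchanging
$(\ell,a,s,\kappa)$ with $(k,b,-s,-\kappa)$. Since
$\delta_V|\Sigma|=\int_\Sigma(a\theta_\ell+b\theta_k)\,d\mu$, we obtain
\begin{equation}\label{eq:varE}
\delta_V\EH=\frac R{32\pi}\int_\Sigma
\big(a(W_\ell+2c\,\theta_\ell)+b(W_k+2c\,\theta_k)\big)\,d\mu .
\end{equation}

\subsection{The first law on balanced spheres}
The next identity applies the mechanism of \cite{Sau} to both null
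directions at once. It does not involve division by an expansion.

\begin{proposition}[First law]\label{prop:law}
Let $\Sigma$ be balanced, with Coulomb frame $(\ell,k)$. For all functions
$a,b$,
\begin{equation}\label{eq:law}
\delta_{a\ell+bk}\EH=\frac R{32\pi}\int_\Sigma
(a\mathcal F_\ell+b\mathcal F_k)\,d\mu,
\end{equation}
where
\begin{align*}
\mathcal F_\ell&=\theta_\ell\big(2|d\varphi-s|^2+\Ein(\ell,k)\big)
-\theta_k\big(|\mathring\chi_\ell|^2+\Ein(\ell,\ell)\big),\\
\mathcal F_k&=\theta_k\big(2|d\varphi+s|^2+\Ein(\ell,k)\big)
-\theta_\ell\big(|\mathring\chi_k|^2+\Ein(k,k)\big).
\end{align*}
In particular, if $\theta_\ell\geq0\geq\theta_k$ and the dominant energy
condition holds, then $\delta_V\EH\geq0$ for every outward achronal $V$.
\end{proposition}

\begin{proof}
Since $\theta_\ell$ is a constant multiple of $e^\varphi$, we have
$d\theta_\ell=\theta_\ell\,d\varphi$ and
$\Delta_h\theta_\ell=\theta_\ell(\Delta_h\varphi+|d\varphi|^2)$. Insert
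these, $\dv_hs=0$ and \eqref{eq:phi} into \eqref{eq:W}. The result is
$W_\ell+2c\,\theta_\ell=\mathcal F_\ell$. In the same way
$W_k+2c\,\theta_k=\mathcal F_k$. Under the last hypotheses,
$\mathcal F_\ell\geq0\geq\mathcal F_k$ pointwise.
\end{proof}

On a symmetry sphere only the Einstein terms remain, and \eqref{eq:law} is
the variation formula of the Misner--Sharp mass. When $\theta_\ell=0$ it
is an area law of the kind found by Ashtekar and Krishnan \cite{AK}.

\subsection{The linearized equations}
Call $\Sigma$ a \emph{model sphere} if $\Ein=0$ along $\Sigma$,
$\mathring\chi_\ell=\mathring\chi_k=0$, $K$ is constant, $\EH>0$, and some
null frame has $s=0$ and constant expansions. A model sphere is balanced,
with $\varphi=0$. Every symmetry sphere of $g_m$ is a model sphere, with
$\EH=m$.

\begin{lemma}[Nondegeneracy]\label{lem:lin}
Vary a model sphere with velocity $V=a\ell+bk$, keeping the frame Coulomb.
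Put $w=a\theta_\ell+b\theta_k$ and $\mathcal D=2\Delta_h+4K-6c$. Then, up
to additive constants,
\begin{gather}
\kappa=\tfrac12(a\theta_\ell-b\theta_k),\qquad
\Delta_h\delta\varphi=-\tfrac32c\,w,\label{eq:lin1}\\
\delta(e^{-\varphi}\theta_\ell)=\mathcal Db-\theta_\ell\,\delta\varphi,
\qquad
\delta(e^{-\varphi}\theta_k)=\mathcal Da-\theta_k\,\delta\varphi.
\label{eq:lin2}
\end{gather}
On pairs of functions modulo constants, \eqref{eq:lin2} defines an
isomorphism $C^{j+2,1/2}\to C^{j,1/2}$ for every $j\geq0$.
\end{lemma}

\begin{proof}
The second fundamental form is parallel. By the Codazzi equation, the
components of $\operatorname{Rm}$ with three tangential entries and one
normal entry vanish. For tangential $Y$, the equations
$\operatorname{Ric}(Y,\ell)=\operatorname{Ric}(Y,k)=0$ then give
$\langle\operatorname{Rm}(V,Y)\ell,k\rangle=0$. Since the frame stays
normal,
\[
\nabla_V\ell=\kappa\ell+2\nabla^hb,\qquad
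\nabla_Vk=-\kappa k+2\nabla^ha .
\]
Differentiating the definition of $s$, we find
\[
\delta s=d\kappa-\chi_\ell(\cdot,\nabla^ha)+\chi_k(\cdot,\nabla^hb)
=d\big(\kappa-\tfrac12(a\theta_\ell-b\theta_k)\big).
\]
The Coulomb condition gives $\dv_h\delta s=0$, which proves the formula
for $\kappa$. Now \eqref{eq:vartheta} and $\theta_\ell\theta_k=4c-4K$ give
$\delta\theta_\ell=\mathcal Db$ and $\delta\theta_k=\mathcal Da$ up to
constants. Also $\delta h=wh$, so $\delta K=-\frac12\Delta_hw-Kw$. Hence
\[
\delta\big(K+\tfrac14\theta_\ell\theta_k\big)
=-\tfrac12\Delta_hw-Kw+\tfrac14\mathcal Dw=-\tfrac32c\,w .
\]
This proves \eqref{eq:lin1} and \eqref{eq:lin2}.

The operator is a compact perturbation of
$(a,b)\mapsto(2\Delta_hb,2\Delta_ha)$, so it suffices to prove
injectivity. It preserves each eigenspace $-\Delta_h=L/R^2$, where
$L\in\{2,6,12,\dots\}$. On this space
\begin{equation}\label{eq:modes}
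\mathcal D=-\frac2{R^2}\Big(L-2+\frac{6\EH}R\Big)<0,\qquad
\delta\varphi=\frac{3\EH}{LR}\,w .
\end{equation}
Suppose that both expressions in \eqref{eq:lin2} vanish. Multiply them by
$\theta_k$ and $\theta_\ell$, respectively, and add. With
$N=R^2|\vec H|^2/4=1-2\EH/R$, this gives
\[
\Big(L-2+\frac{6\EH}R\Big(1-\frac{2N}L\Big)\Big)w=0 .
\]
The factor is positive because $N<1$. Thus $w=0$ and $\delta\varphi=0$,
and then $a=b=0$.
\end{proof}

\section{Graphs near null infinity}\label{sec:graphs}

From now on $g$ is $\eps$-close to Schwarzschild. The symbols $D$,
$\Delta$ and $\dv$ without a subscript, and contractions written with a
dot, refer to $\sigma$. A bar denotes the $\sigma$-mean. The projections
$\Pi_1$, $\Pi_{\geq1}$ and $\Pi_{\geq2}$ select the spherical harmonics of
the indicated degrees. We identify $q\in\mathbb R^3$ with the function
$q\cdot\omega$. Constants in $O(\eps)$ depend only on the fixed background,
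and not on $I$.

We consider the graphs
\begin{equation}\label{eq:graph}
t=\tau+f(\omega),\qquad y=x\,v(\omega).
\end{equation}
Let $\mathcal B_\delta$ be the set of pairs $(f,v)$ with $\bar f=0$,
$\bar v=1$ and $\|(f,v-1)\|_{C^{4,1/2}}<\delta$. The normalization only
says that $\tau$ and $x$ are the means of $t$ and $y$.

Quantities with a tilde refer to $\tilde g$. If $(\tilde\ell,\tilde k)$ is
a null frame for $\tilde g$, then $(\ell,k)=(y\tilde\ell,y\tilde k)$ is one
for $g$. It has the same connection form $s$, and
\begin{equation}\label{eq:conf}
\theta_\ell=y\tilde\theta_\ell-2\tilde\ell(y),\qquad
\theta_k=y\tilde\theta_k-2\tilde k(y).
\end{equation}
The Coulomb condition is conformally invariant. These quantities, and the
metric $\hat h=x^2h=v^{-2}\tilde h$, are therefore also defined at $x=0$.
We write $K_v$ for the Gauss curvature of $v^{-2}\sigma$.

\subsection{Expansion of the geometry}
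For the cut $t=\tau+f$ of $\scri$, let $C_f(\omega)=C(\tau+f(\omega),\omega)$
and
\begin{gather*}
S=C_f-2D^2f+(\Delta f)\sigma,\qquad
\mathsf m_f=\big(\mathsf m-\tfrac14\dv\dv C\big)\big|_{t=\tau+f}
+\tfrac14\dv\dv C_f,\\
\mathcal M[f]=\mathsf m_f+\tfrac14\dv\dv S .
\end{gather*}
The trace-free tensor $S$ and the function $\mathsf m_f$ are the shear and
the mass aspect in the Bondi frame supertranslated to the cut; see
\cite{CWWY}. The Bondi energy-momentum of the cut is the linear form
\[
P(w)=\overline{w\,\mathsf m_f}=\overline{w\,\mathcal M[f]},\qquad
w=w_0+w_1\cdot\omega .
\]
Its norm with respect to the quadratic form $w_0^2-|w_1|^2$ is the
\emph{Bondi rest mass}. Finally, let $\alpha=d\log\theta_\ell-s$. This
one-form is invariant under boosts.

\begin{lemma}[Expansion at null infinity]\label{lem:exp}
Fix $\tau$ and $f,v\in C^{4,1/2}$ with $v>0$. Normalize the frame by
$\tilde\ell(y)=-1$. At $x=0$,
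\begin{equation}\label{eq:frame0}
\tilde\ell=-\partial_y+Df+\tfrac12|Df|^2\partial_t,\qquad
\tilde k=2\partial_t,\qquad \theta_\ell=2,\qquad s=0 .
\end{equation}
As $x\to0$, we have $\theta_k=O(x^2)$, $\tilde k(y-xv)=O(x^2)$, and
\begin{align}
\alpha&=-\tfrac x2\,v^2\dv(S/v)+O(x^2),\label{eq:alpha}\\
\big(K-\tfrac14|\vec H|^2-\dv_h\alpha\big)\,d\mu
&=2x\,v\,\mathcal M[f]\,d\sigma+O(x^2).\label{eq:aspect}
\end{align}
\end{lemma}

The computation is carried out in Appendix~\ref{app}.

\subsection{Dependence on the parameters}
For small $x$, normalize the Coulomb frame by $\overline{\theta_\ell}=2$
and the potential by $\bar\varphi=0$. Define
\[
A=e^{-\varphi}\theta_\ell,\qquad B=x^{-2}e^{-\varphi}\theta_k .
\]

\begin{lemma}[Regularity up to null infinity]\label{lem:smooth}
Let $x_0$, $\delta_0$ and $\eps$ be small. The $C^{2,1/2}$-valued maps
$x^{-1}(A-2)$, $B$, $x^{-1}\varphi$, $x^{-1}s$ and the functions $\EH$,
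$xR$ of $(\tau,x,f,v)$ extend smoothly to
$I\times[0,x_0]\times\mathcal B_{\delta_0}$. Their derivatives of order at
most six are uniformly bounded and differ by $O(\eps)$ from those for
$g_m$. At $x=0$,
\begin{equation}\label{eq:limit}
B=-2K_v,\qquad
\EH=\big(\overline{v^{-2}}\big)^{1/2}\;\overline{v\,\mathcal M[f]} .
\end{equation}
\end{lemma}

\begin{proof}
The metric $\hat h\in C^{3,1/2}$, the Coulomb frame in $C^{3,1/2}$, and
$s,\theta_\ell,\theta_k\in C^{2,1/2}$ are built by four kinds of
operations. These are composition of $\tilde g$ and its first derivatives
with the graph map, differentiation on $\mathbb S^2$, smooth pointwise
operations, and inversion of $\Delta_{\hat h}$ modulo constants. They
therefore depend smoothly on $(\tau,x,f,v)$, including at $x=0$. The
$C^{20}$ bound shows that their derivatives of order at most twelve are
bounded and differ by $O(\eps)$ from those for $g_m$.

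If a smooth Banach-valued map $u$ vanishes at $x=0$, then
$x^{-1}u(x)=\int_0^1\partial_xu(\lambda x)\,d\lambda$. So division by $x$
preserves smoothness and costs one derivative in the estimates. By
Lemma~\ref{lem:exp} this applies twice to $\theta_k$. Hence
\[
Q:=x^{-2}\big(K-\tfrac14|\vec H|^2\big)
=K_{\hat h}+\tfrac14x^{-2}\theta_\ell\theta_k\in C^{1,1/2}
\]
is smooth in the parameters. It vanishes at $x=0$ by \eqref{eq:alpha} and
\eqref{eq:aspect}. Since $\Delta_{\hat h}\varphi$ equals $Q$ minus its
$\hat h$-mean, $\varphi$ is smooth in the parameters and vanishes at $x=0$.
By \eqref{eq:frame0}, $s=0$ and $A=2$ there. Finally,
$\EH=\frac{xR}{8\pi}\int x^{-1}Q\,d\hat\mu$. At most three successive
divisions have been used. The identities \eqref{eq:limit} follow from
$Q|_{x=0}=0$ and from the integral of \eqref{eq:aspect}.
\end{proof}

\section{Existence and uniqueness of the foliation}\label{sec:exist}

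\begin{theorem}[The balanced foliation]\label{thm:exist}
There are $\eps_0,\delta,C_0>0$, depending only on $m$, $x_*$ and $p$, with
the following property. Let $g$ be $\eps$-close to Schwarzschild, with
$\eps\leq\eps_0$.
\begin{enumerate}
\item[(i)] For every $(\tau,x)\in I\times(0,x_*]$ there is exactly one
$(f,v)\in\mathcal B_\delta$ whose graph \eqref{eq:graph} is balanced. We
denote this graph by $\Sigma_{\tau,x}$.
\item[(ii)] The map $(\tau,x)\mapsto(f,v-1)\in C^{4,1/2}$ extends smoothly
to $x=0$. It and its first derivatives are bounded by $C_0\eps$.
\item[(iii)] The spheres $\Sigma_{\tau,x}$ with $x>0$ form a smooth
foliation. It covers all points of $M$ with $y\leq x_*-C_0\eps$ and
$[t-C_0\eps,t+C_0\eps]\subset I$. The cuts $\Sigma_{\tau,0}$ foliate the
corresponding part of $\scri$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to the translations}
For $0\leq x\leq x_0$, consider
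\[
G(f,v)=\big(x^{-1}\Pi_{\geq1}A,\ \Pi_{\geq2}B,\ \Pi_1f\big).
\]
We first compute its derivative for $g_m$ at $(f,v)=(0,1)$. For
$0<x\leq1/(4m)$, the frame is $\ell=r\partial_r$,
$k=r^{-1}(2\partial_t-N\partial_r)$, with $\theta_\ell=2$ and
$\theta_k=-2Nx^2$. A variation $(\dot f,\dot v)$ has velocity
$\dot f\partial_t-r\dot v\partial_r$. Thus
\[
a=-\dot v+\tfrac12Nx\dot f,\qquad b=\frac{\dot f}{2x},\qquad w=-2\dot v .
\]
On the eigenspace $-\Delta=L\geq2$, put $z=L-2+6mx$. Equations
\eqref{eq:lin2} and \eqref{eq:modes} give
\begin{equation}\label{eq:DG}
x^{-1}\delta A=-z\dot f+\frac{12m}L\,\dot v,\qquad
\delta B=\Big(2z-\frac{12mxN}L\Big)\dot v-xNz\dot f .
\end{equation}
By continuity these also hold at $x=0$. There, on the harmonics of degree
at least two, $DG$ is triangular with diagonal entries $\Delta+2$ and
$-2(\Delta+2)$. In degree one it is
$(\dot f,\dot v)\mapsto(6m\dot v,\dot f)$. Hence it is an isomorphism onto
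$\Pi_{\geq1}C^{2,1/2}\times\Pi_{\geq2}C^{2,1/2}\times\mathbb R^3$.

We apply Lemma~\ref{lem:smooth} and the inverse function theorem, after
decreasing $x_0$ and $\delta_0$. For small $\eps$ and all
$(\tau,x)\in I\times[0,x_0]$, the map $G$ is a diffeomorphism from
$\mathcal B_{\delta_0}$ onto a set containing a fixed ball about the
origin. For $q$ in a fixed ball of $\mathbb R^3$, define
\[
(f,v)(\tau,x,q)=G^{-1}(0,0,q),\qquad \xi(\tau,x,q)=\Pi_1B\in\mathbb R^3 .
\]
Both maps are smooth, and they are $O(\eps)$-close in $C^5$ to the
corresponding maps for $g_m$. On these graphs $A$ is constant and
$B=\bar B+\xi\cdot\omega$. For $x>0$, such a graph is balanced exactly when
$\xi=0$.

For $g_m$ we have $\xi(\tau,x,0)=0$. In degree one $z=6mx$, so $\delta A=0$
forces $\dot v=x\dot f$. Then \eqref{eq:DG} gives
$\delta B=12mx^2(1-N)\dot f$, that is,
\begin{equation}\label{eq:24}
D_q\xi(\tau,x,0)=24m^2x^3\operatorname{Id}\qquad\text{for }g=g_m .
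\end{equation}

\subsection{The cancellation}
We use the Kazdan--Warner identity \cite{KW}: for a metric on
$\mathbb S^2$ with Gauss curvature $K'$ and area form $d\mu'$, every
conformal Killing field $X$ satisfies $\int X(K')\,d\mu'=0$.

\begin{proposition}[Third-order vanishing]\label{prop:cancel}
For every metric $g$ as above and all fixed $\tau$ and $q$,
\[
\xi(\tau,x,q)=O(x^3)\qquad\text{as }x\to0 .
\]
Moreover, at $x=0$ the metric $v^{-2}\sigma$ has constant curvature.
\end{proposition}

\begin{proof}
At $x=0$, \eqref{eq:limit} gives $-2K_v=\bar B+\xi\cdot\omega$. The
Kazdan--Warner identity with $X=D(\xi\cdot\omega)$ shows that $\xi=0$. Thus
$\hat h_0=v^{-2}\sigma$ has constant curvature.

For $x>0$, equation \eqref{eq:phi} shows that $e^{2\varphi}\hat h$ has
Gauss curvature
\[
x^{-2}e^{-2\varphi}(K-\Delta_h\varphi)=x^{-2}c\,e^{-2\varphi}-\tfrac14AB .
\]
Since $A$ and $c$ are constant, every conformal Killing field $X$ of
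$\hat h$ satisfies
\begin{equation}\label{eq:KW}
A\int X(\xi\cdot\omega)\,e^{2\varphi}\,d\hat\mu
=-8x^{-2}c\int X(\varphi)\,d\hat\mu .
\end{equation}
By Lemma~\ref{lem:smooth}, $x^{-2}c=2x\EH/(xR)^3=O(x)$.

Let $X_0$ be the $\hat h_0$-gradient of a first eigenfunction of
$\hat h_0$. It is a conformal Killing field of $\hat h_0$, and hence of
$\sigma$. The conformal Killing operator on a sphere is elliptic, and it is
surjective because there are no holomorphic quadratic differentials. Its
kernel therefore depends smoothly on the metric. So we may choose
$X=X_0+O(x)$ in \eqref{eq:KW}.

Since $A$ is constant, $d\varphi=\alpha+s$ in the Coulomb frame. Write
$\alpha=x\alpha_1+O(x^2)$ and $s=xs_1+O(x^2)$. The form $s_1$ is co-closed
for $\hat h_0$, and $X_0$ is a gradient, so $\int s_1(X_0)\,d\hat\mu_0=0$.
The form $\alpha$ vanishes at $x=0$ for every $(f,v)$. Hence $\alpha_1$ is
given by \eqref{eq:alpha}, evaluated at $(f,v)(\tau,0,q)$, and
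\[
\int\alpha_1(X_0)\,d\hat\mu_0
=-\frac12\int\dv(S/v)(X_0)\,d\sigma
=\frac12\int v^{-1}S\cdot DX_0\,d\sigma=0 .
\]
The last equality holds because $S$ is symmetric and trace-free. Therefore
$\int X(\varphi)\,d\hat\mu=O(x^2)$, and \eqref{eq:KW} becomes
\[
\int X_0(\xi\cdot\omega)\,d\hat\mu_0=O(x|\xi|)+O(x^3).
\]
The left side pairs $\xi$ with the three-dimensional space of fields $X_0$.
This pairing is nondegenerate for $v=1$, and hence for all our $v$ if
$\delta_0$ was chosen small. It follows that $\xi=O(x^3)$.
\end{proof}

\subsection{Construction of the leaves}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
\emph{The range $x\leq x_0$.} By Proposition~\ref{prop:cancel} and Taylor's
formula, $\xi=x^3\Xi$, where
\[
\Xi(\tau,x,q)=\frac12\int_0^1(1-\lambda)^2\,
(\partial_x^3\xi)(\tau,\lambda x,q)\,d\lambda .
\]
Thus $\Xi$ is smooth and $O(\eps)$-close in $C^2$ to the map $\Xi_m$ for
$g_m$. By \eqref{eq:24},
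\[
\Xi_m(\tau,x,0)=0,\qquad D_q\Xi_m(\tau,x,0)=24m^2\operatorname{Id},
\qquad 0\leq x\leq x_0 .
\]
The implicit function theorem gives a unique zero $q(\tau,x)$ of $\Xi$ in a
fixed small ball. It is smooth up to $x=0$ and is $O(\eps)$ in $C^1$. The
corresponding graph is balanced for $x>0$ and satisfies (ii). Conversely,
let $(f,v)\in\mathcal B_\delta$ be balanced, with $\delta$ small. Then
$G(f,v)=(0,0,q)$ with $q$ in that ball, and $\Xi(\tau,x,q)=0$. This proves
uniqueness.

\emph{The range $x_0/2\leq x\leq x_*$.} Fix a future timelike vector field
for $g_m$ that is invariant under rotations and translations of $t$.
Normalize the Coulomb frame so that the product of $\ell$ with this field
has mean $-1$, and set
\[
\Psi(f,v)=\big(\Pi_{\geq1}(e^{-\varphi}\theta_\ell),\
\Pi_{\geq1}(e^{-\varphi}\theta_k)\big).
\]
As in Lemma~\ref{lem:smooth}, this map is smooth and $O(\eps)$-close in
$C^6$ to the one for $g_m$. The latter vanishes at $(0,1)$, and its
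derivative there is invertible by Lemma~\ref{lem:lin}. The inverse is
uniformly bounded, because the range of $x$ is compact and $g_m$ does not
depend on $t$. The implicit function theorem gives (i) and (ii). By
uniqueness, the two constructions agree on the overlap.

\emph{Smoothness.} Let $x>0$. If a balanced graph is of class $C^{j,1/2}$
with $j\geq4$, then $\varphi$ and the Coulomb frame are of class
$C^{j-1,1/2}$. So is $\vec H$, since it equals $e^\varphi$ times a constant
combination of $\ell$ and $k$. The prescribed mean curvature system for a
spacelike graph has principal part $h^{ij}\partial_i\partial_j(f,v)$.
Schauder theory therefore gives $C^{j+1,1/2}$, and the leaves are smooth.
In both ranges the construction shows that the linearized equations are
invertible at each leaf. By the same regularity argument, they are
invertible on every $C^{j,1/2}$. The implicit function theorem in these
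spaces gives joint smoothness in $(\tau,x,\omega)$.

\emph{Foliation.} For fixed $\omega$, the map
$(\tau,x)\mapsto(\tau+f,xv)$ is $O(\eps)$-close in $C^1$ to the identity on
the convex set $I\times[0,x_*]$. It is therefore injective, with invertible
differential. For $(t,y)$ as in (iii), including $y=0$, a preimage is given
by the fixed point of the contraction $(\tau,x)\mapsto(t-f,y/v)$.
\end{proof}

\section{Hawking energy: trapping, monotonicity, and rigidity}
\label{sec:energy}

\begin{theorem}[Misner--Sharp properties]\label{thm:energy}
For small $\eps$, the foliation of Theorem~\ref{thm:exist} has the
following properties.
\begin{enumerate}
\item[(i)] On every leaf, $\EH=m+O(\eps)>0$ and $\theta_k<0$, and
$\theta_\ell$ has the sign of $R-2\EH$ at every point. The leaves with
$R=2\EH$ form a smooth marginally trapped tube $\mathcal H$.
\item[(ii)] The Bondi energy-momentum of $\Sigma_{\tau,0}$ is future
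timelike, and its rest mass is
$M_B(\tau)=\lim_{x\to0}\EH(\Sigma_{\tau,x})$.
\end{enumerate}
If the dominant energy condition holds, then in addition:
\begin{enumerate}
\item[(iii)] $\delta_V\EH\geq0$ for every outward achronal variation $V$ of
every leaf with $2\EH\leq R$.
\item[(iv)] The tube $\mathcal H$ is nowhere timelike, the area of its
leaves is nondecreasing in $\tau$, and $M_B(\tau)$ is nonincreasing.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Lemma~\ref{lem:smooth} and Theorem~\ref{thm:exist}, $\EH-m$ and
$xR-1$ are $O(\eps)$ in $C^1$ as functions of $(\tau,x)$. For small $x$ we
have $B=-2N+O(\eps)<0$. In the remaining compact range, $\theta_k<0$
because this holds for $g_m$. The function $\theta_\ell$ is a constant
multiple of $e^\varphi$, and
\[
1-\frac{2\EH}R=-\frac1{16\pi}\int_\Sigma\theta_\ell\theta_k\,d\mu .
\]
This gives the sign of $\theta_\ell$. The left side is $1-2mx+O(\eps)$ in
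$C^1$. Its zero set is therefore a smooth graph $x=x_{\mathcal H}(\tau)$,
with $x_{\mathcal H}=1/(2m)+O(\eps)$ in $C^1$.

(ii) On a leaf with small $x>0$ we have $\dv_h\alpha=\Delta_h\varphi$. The
left side of \eqref{eq:aspect} is then $c\,d\mu$. Divide by $x$ and let
$x\to0$. It follows that $\mathcal M[f]$ is a constant multiple of $v^{-3}$
on the limit cut. By Proposition~\ref{prop:cancel}, $v$ has a positive
multiple $v_0$ such that $v_0^{-2}\sigma$ has curvature one. Hence
$v_0=\sqrt{1+|e|^2}+e\cdot\omega$ for some $e\in\mathbb R^3$, which is a
unit future timelike translation.

Write $\mathcal M[f]=M_0v_0^{-3}$. Since $\overline{v_0^{-2}}=1$, equation
\eqref{eq:limit} gives $\lim\EH=M_0$, and $M_0>0$ by (i). For a translation
$w$, the mean $\overline{w\,v_0^{-3}}$ is the Lorentzian product of $w$ and
$v_0$. Indeed, this is clear for $v_0=1$, and both sides are invariant
under the conformal group of $\mathbb S^2$. So $P$ is dual to $M_0v_0$, and
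its norm is $M_0$.

(iii) This follows from (i) and Proposition~\ref{prop:law}.

(iv) Let $a\ell+bk$ be the normal velocity of
$\tau\mapsto\Sigma_{\tau,x_{\mathcal H}(\tau)}$. For $g_m$ it is a positive
multiple of $\ell$, so $a>0$. We argue as in \cite{AMS}. Since
$\theta_\ell\equiv0$ on $\mathcal H$, equation \eqref{eq:vartheta} gives
\[
2\Delta_hb-4s(\nabla^hb)-\Big(\frac1{2m^2}+O(\eps)\Big)b
=a\big(|\mathring\chi_\ell|^2+\Ein(\ell,\ell)\big)\geq0 .
\]
By the maximum principle, $b\leq0$. Thus $\mathcal H$ is nowhere timelike,
and $R=2\EH$ is nondecreasing along it by (iii).

Finally, fix $0<\rho<1$ and move the leaves in the parameter direction
$-\partial_\tau-\rho\,\partial_x$. At $x=0$ the velocity is
$V=-(1+O(\eps))\partial_t-\rho v\,\partial_y$. By \eqref{eq:frame0},
\[
\tilde g(V,\tilde k)=-2\rho v<0,\qquad
\tilde g(V,\tilde\ell)=1+O(\eps)>0 .
\]
The variation is therefore outward achronal for small $x>0$. By (iii) and
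continuity, $\partial_\tau\EH+\rho\,\partial_x\EH\leq0$ at $x=0$. Letting
$\rho\to0$ gives $M_B'\leq0$.
\end{proof}

We now join the horizon to null infinity. Choose a smooth function
$T\geq0$ on $[0,x_*]$ such that the hypersurfaces $t=\tau+T(y)$ are
spacelike for $y^2g_m$ up to $y=0$, with decreasing $y$ as the outward
direction. Such a function exists because the admissible values of $T'(y)$
form a nonempty open interval at each $y$. Let $I=[0,\infty)$. Along the
leaves $\Sigma_{\tau+T(x),x}$, the quantity $1-2\EH/R$ is strictly
decreasing in $x$. Exactly one of them lies in $\mathcal H$; call it
$\Sigma^{\mathcal H}_\tau$ and its parameter $x_\tau$. Let $\mathcal T_\tau$
be the union of these leaves over $0<x<x_\tau$.

\begin{corollary}[Penrose deficit and rigidity]\label{cor:penrose}
Let $I=[0,\infty)$, let $\eps$ be small, and assume the dominant energy
condition. Then $\mathcal T_\tau$ is a spacelike hypersurface. If
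$a\ell+bk$ is the normal velocity of its leaves for decreasing $x$, then
\begin{equation}\label{eq:deficit}
M_B(\tau+T(0))-\sqrt{\frac{|\Sigma^{\mathcal H}_\tau|}{16\pi}}
=\int_0^{x_\tau}\frac R{32\pi}\int_{\Sigma_{\tau+T(x),x}}
(a\mathcal F_\ell+b\mathcal F_k)\,d\mu\,dx,
\end{equation}
and the integrand is pointwise nonnegative. If the left side vanishes, the
initial data on $\mathcal T_\tau$ are those of a spherically symmetric
slice of a Schwarzschild spacetime. Moreover, every leaf
$\Sigma\subset\mathcal H$ satisfies
$\sqrt{|\Sigma|/16\pi}\leq\inf_\tau M_B(\tau)$.
\end{corollary}

\begin{proof}
For $g_m$, the velocity satisfies
$\tilde g(V,\tilde k)<0<\tilde g(V,\tilde\ell)$ uniformly on $[0,x_*]$.
These inequalities persist by Theorem~\ref{thm:exist}(ii). Thus $a>0>b$,
and $\mathcal T_\tau$ is spacelike. Integrating \eqref{eq:law} gives
\eqref{eq:deficit}. The last assertion follows by letting $\tau\to\infty$
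and using Theorem~\ref{thm:energy}(iv).

Suppose that the deficit vanishes. Each leaf of $\mathcal T_\tau$ has
$\theta_\ell>0>\theta_k$, so
\[
d\varphi=s=0,\qquad \mathring\chi_\ell=\mathring\chi_k=0,\qquad
\Ein(\ell+k,\ell+k)=0 .
\]
The dominant energy condition gives $\Ein=0$ along the leaf. The expansions
are constant because the leaf is balanced, and $K$ is constant by
\eqref{eq:phi}. Thus every leaf is a model sphere. By Lemma~\ref{lem:lin},
$a$, $b$ and $\kappa$ are constant on each leaf.

After a constant boost on each leaf we may assume $b=-a$. Identify the
leaves by the normal flow. Then $\delta_Vh=wh$ with $w$ constant, so the
induced metric is $4a(x)^2dx^2+R(x)^2\sigma$. The unit normal of
$\mathcal T_\tau$ is $\frac12(\ell+k)$. The tangential, mixed and radial
parts of its second fundamental form are
$\frac14(\theta_\ell+\theta_k)h$, $s=0$ and $\kappa/(2a)$. These are
spherically symmetric vacuum data with Misner--Sharp mass $\EH>0$, and
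Birkhoff's theorem applies.
\end{proof}

\section{Relation with area-constrained Willmore surfaces}
\label{sec:willmore}

In the terminology of \cite{PD}, a surface is \emph{area-constrained
Willmore in the direction $a\ell+bk$}, with multiplier
$\lambda\in\mathbb R$, if
\[
aW_\ell+bW_k=-\lambda(a\theta_\ell+b\theta_k).
\]
The \emph{constant-angle} directions are
\[
V_\beta=\vec H+\beta\vec H^\star
=-\tfrac{1+\beta}2\,\theta_k\,\ell-\tfrac{1-\beta}2\,\theta_\ell\,k,
\qquad\beta\in\mathbb R .
\]
Under the dominant energy condition, the positivity and rigidity theorem of
\cite{PD} applies to them when $\vec H$ is spacelike, $|\beta|<1$ and
$\lambda\geq0$.

\subsection{Existence in bounded regions}

\begin{theorem}[Willmore foliations]\label{thm:willmore}
Let $2m<r_1<r_2<\infty$, and let $\eps$ be small, depending also on $r_1$
and $r_2$. For each $(\tau,x)\in I\times[1/r_2,1/r_1]$ there is a unique
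$(f,v)$ in a fixed small ball $\mathcal B_{\delta'}$ whose graph is
area-constrained Willmore in both null directions. These graphs form a
smooth foliation and have spacelike mean curvature vector. Each is
area-constrained Willmore in every direction $V_\beta$, with positive
multiplier if $|\beta|\leq1$.
\end{theorem}

\begin{proof}
The graphs near the symmetry spheres have $\theta_\ell>0>\theta_k$. In a
Coulomb frame, \eqref{eq:W} and \eqref{eq:phi} give
\begin{equation}\label{eq:Wlog}
\frac{W_\ell}{\theta_\ell}=2\Delta_h\log(e^{-\varphi}\theta_\ell)-2c
+\Big[2|\alpha|^2+\Ein(\ell,k)-\frac{\theta_k}{\theta_\ell}
\big(|\mathring\chi_\ell|^2+\Ein(\ell,\ell)\big)\Big],
\end{equation}
and similarly for $W_k/\theta_k$. For $g_m$, the bracket vanishes to second
order at the symmetry spheres. Consider the map
\[
(f,v)\mapsto\big(\Pi_{\geq1}(W_\ell/\theta_\ell),\
\Pi_{\geq1}(W_k/\theta_k)\big)\in C^{0,1/2}.
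\]
Its derivative at a symmetry sphere is the operator \eqref{eq:lin2}
followed by $(2\theta_\ell^{-1}\Delta_h,\,2\theta_k^{-1}\Delta_h)$, and so
is an isomorphism. Existence, uniqueness and the foliation property follow
as in the compact range of Theorem~\ref{thm:exist}. So does smoothness: on
a $C^{j,1/2}$ solution, \eqref{eq:Wlog} and its analogue give
$\vec H\in C^{j-1,1/2}$.

We obtain $W_\ell=-\lambda_\ell\theta_\ell$ and $W_k=-\lambda_k\theta_k$,
with $\lambda_\ell,\lambda_k=4mx^3+O(\eps)>0$. The equation in the
direction $V_\beta$ then holds with
$\lambda=\frac{1+\beta}2\lambda_\ell+\frac{1-\beta}2\lambda_k$.
\end{proof}

\subsection{The obstruction from recoil}
Let $\mathcal L=-\partial_t(\mathsf m-\frac14\dv\dv C)$. In vacuum,
$\mathcal L=\frac18|\partial_tC|^2$. On a cut, $\overline{\mathcal L}$ and
$\overline{\mathcal L\omega}$ are the rates at which energy and linear
momentum are radiated.

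\begin{proposition}[No recoil]\label{prop:recoil}
There are absolute constants $\rho_0,C_1>0$ with the following property.
Suppose that graphs with parameters $(\tau,x_i,f_i,v_i)$ are
area-constrained Willmore in the direction $k$, that $x_i\to0$, and that
$(f_i,v_i)\to(f,v)$ smoothly. Suppose that $\mathcal L\geq0$ on the limit
cut, and that $\rho:=\|v-1\|_{C^2}+\sup|\partial_tC|\leq\rho_0$ there. Then
\[
|\overline{\mathcal L\omega}|\leq C_1\,\rho\,\overline{\mathcal L}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:varE}, on each graph $\delta_{b\tilde k}\EH$ is a multiple of
$x_i\,\delta_{b\tilde k}|\Sigma|$, with a factor independent of $b$. By
Lemma~\ref{lem:exp}, this variation changes the graph functions at the
rates
\[
\dot f=b\,\tilde k(t-f)=2b+O(x),\qquad
\dot v=x^{-1}b\,\tilde k(y-xv)=O(x).
\]
Lemma~\ref{lem:smooth} now gives
\[
\delta_{b\tilde k}\EH\to2\big(\overline{v^{-2}}\big)^{1/2}\,
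\overline{v\,D\mathcal M[f]\,b},\qquad
x_i\,\delta_{b\tilde k}|\Sigma|\to-2\int b\,K_vv^{-3}\,d\sigma,
\]
where
$D\mathcal M[f]\,b=-\mathcal Lb+\frac12\dv\dv(b\,\partial_tC)
-\frac14\Delta(\Delta+2)b$. Since $K_v>0$, the choice $b=1$ shows that the
factors converge. Hence, for some constant $\lambda$,
\begin{equation}\label{eq:recoil}
\tfrac14\Delta(\Delta+2)v-\tfrac12\,\partial_tC\cdot D^2v+\mathcal Lv
=\lambda K_vv^{-3}.
\end{equation}

As $\partial_tC$ is trace-free, the first two terms depend only on
$v'=\Pi_{\geq2}v$. Test \eqref{eq:recoil} with $1$ and with $v'$, and use
the embedding $H^2\subset C^0$. This gives
\[
|\lambda|\lesssim\overline{\mathcal L}+\rho\|v'\|_{H^2},\qquad
\|v'\|_{H^2}\lesssim\rho\|v'\|_{H^2}+\overline{\mathcal L}+|\lambda| .
\]
For small $\rho_0$ it follows that
$|\lambda|+\|v'\|_{H^2}\lesssim\overline{\mathcal L}$. Finally, test with
$\omega$. The first term drops out, while $v-1$ and $K_vv^{-3}-1$ are
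$O(\rho)$. This proves the estimate.
\end{proof}

\begin{remark}[Why the equation has to change]
The ratio $|\overline{\mathcal L\omega}|/\overline{\mathcal L}$ depends on
the angular pattern of the radiation and not on its amplitude. If it stays
bounded away from zero on the nearby cuts, Proposition~\ref{prop:recoil}
excludes a Willmore foliation that extends smoothly to $\scri$ and is
$O(\eps)$-close to the symmetric one, for all small $\eps$. By
\eqref{eq:Wlog}, the balanced equations are the two null Willmore equations
with the nonnegative bracket left out. The omitted terms reappear as the
flux in \eqref{eq:law}.
\end{remark}

\section{Positive cosmological constant}\label{sec:dS}

Let $m>0$ and $0<9\Lambda m^2<1$. Let $r_b<r_c$ be the positive zeros of
$N=1-2m/r-\Lambda r^2/3$. With this $N$, and with $p=1$ near $(0,r_b]$ and
$p=-1$ near $[r_c,\infty)$, formula \eqref{eq:gm} defines the
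Schwarzschild--de Sitter metric across both future horizons. Let
$J\subset(0,\infty)$ be a compact interval of radii with $[r_b,r_c]$ in its
interior.

\begin{theorem}[Foliation across both horizons]\label{thm:dS}
Let $g$ be smooth and sufficiently close in $C^{20}$ to the
Schwarzschild--de Sitter metric on a neighborhood of fixed size of
$I\times J\times\mathbb S^2$. Then there is a smooth foliation by balanced
spheres $\Sigma_{\tau,x}$, with $\tau\in I$ and $1/x\in J$, unique as in
Theorem~\ref{thm:exist}. If $\Ein+\Lambda g$ satisfies the dominant energy
condition, then $\mathcal E_\Lambda=\EH-\Lambda R^3/6$ has nonnegative
first variation under every outward achronal variation of every leaf with
$2\EH\leq R$.
\end{theorem}

\begin{proof}
On the background, $\Ein(\ell,k)=2\Lambda$, and the mixed components of the
Ricci tensor still vanish. The computation of Lemma~\ref{lem:lin} therefore
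holds with $c$ replaced by $c-\Lambda/3=2m/R^3$. Accordingly, $\EH$ is
replaced by $m$ in \eqref{eq:modes}. We still have
$N=R^2|\vec H|^2/4<1$, so the linearization is invertible. The argument for
the compact range in Theorem~\ref{thm:exist} gives the foliation.

Next, $\delta_V(\Lambda R^3/6)=\frac R{32\pi}\int_\Sigma
2\Lambda(a\theta_\ell+b\theta_k)\,d\mu$. Hence \eqref{eq:law} holds for
$\mathcal E_\Lambda$, with $\Ein+\Lambda g$ in place of $\Ein$. By
closeness to the background, each leaf has $\theta_\ell>0$ or $\theta_k<0$.
Both expansions are constant multiples of $e^\varphi$. So $2\EH\leq R$
implies $\theta_\ell\geq0\geq\theta_k$, and the monotonicity follows.
\end{proof}

We recall the stability theorem of Hintz and Vasy
\cite[Theorem~1.1 and the discussion after it]{HV}. Consider smooth data
for $\Ein+\Lambda g=0$ that are close to Schwarzschild--de Sitter data on a
compact slice extending slightly past both horizons. The solution exists on
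the union of all future time translates of the slice. There it equals a
nearby Kerr--de Sitter metric plus an exponentially decaying tensor, and
both depend continuously on the data in the smooth topology. In particular,
the hypothesis of Theorem~\ref{thm:dS} holds for a suitable $J$ and
$I=[\tau_0,\infty)$. This proves the following.

\begin{corollary}\label{cor:HV}
For all smooth vacuum data sufficiently close to these Schwarzschild--de
Sitter data, the development carries a balanced foliation that crosses both
horizons and exists for all future time. On its leaves with $2\EH\leq R$,
the energy $\mathcal E_\Lambda$ has nonnegative first variation in every
outward achronal direction.
\end{corollary}

\appendix
\section{The expansion at null infinity}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
We take $\tau=0$, write $\dot C=\partial_tC$, and let $\odot$ be the
symmetrized product. Gradients $\tilde\nabla$ and Hessians refer to
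$\tilde g$. The quantities $\dot C$, $\dv C$, $\dv\dot C$ and $\dv\dv C$
are evaluated at $t=f$ after differentiation. Thus
\begin{equation}\label{eq:chain}
\dv C_f=\dv C+\dot C(Df),\qquad \dv S=\dv C_f-d(\Delta+2)f .
\end{equation}
The graph has tangent vectors
$T_i=\partial_i+f_i\partial_t+xv_i\partial_y$ and induced metric
\begin{equation}\label{eq:htilde}
\tilde h=\gamma+2x\,df\odot dv+O(x^2)
=\sigma+x(vC_f+2\,df\odot dv)+O(x^2).
\end{equation}

\emph{The Hessian of $y$.} By \eqref{eq:BS},
\[
\tilde g^{-1}=e^{-2\eta}\big(2\,\partial_y\odot(\partial_t+U)
+y^2F\,\partial_y\odot\partial_y\big)+\gamma^{-1}.
\]
Hence $n:=\tilde\nabla y=e^{-2\eta}(\partial_t+y^2Z)$, where
$Z=\partial_y-\frac12\dv C+O(y)$. Writing $\mathscr L$ for the Lie
derivative, we have
\begin{equation}\label{eq:hess}
2\Hess y=\mathscr L_n\tilde g
=e^{-2\eta}\big(\partial_t\tilde g+y^2\mathscr L_Z\tilde g
+4y\,dy\odot Z^\flat\big)-4\,d\eta\odot dy,
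\end{equation}
where
\[
\partial_t\tilde g=\partial_t\gamma+y^2\dv\dot C\odot dt
+O(y^2)\,dt\odot dy+O(y^3).
\]
In particular $\Hess y=0$ on $\scri$. On the graph, $Z^\flat$ pulls back to
$df-\frac12\dv C+O(x)$, and $d\eta\odot dy$ pulls back to $O(x^3)$. Using
\eqref{eq:htilde}, $\tr_\gamma\partial_t\gamma=0$ and $\tr_\sigma C=0$, we
find
\begin{align*}
\tr_{\tilde h}\partial_t\tilde g
&=-2xy\,\dot C(Df,Dv)+y^2\dv\dot C\cdot Df+O(x^3),\\
\tr_{\tilde h}\mathscr L_Z\tilde g
&=-\dv\dv C-\dv\dot C\cdot Df+O(x).
\end{align*}
With \eqref{eq:chain}, this gives
\begin{equation}\label{eq:trhess}
y^{-1}\tr_{\tilde h}\Hess y
=x\big(2Df\cdot Dv-\dv C_f\cdot Dv-\tfrac12v\dv\dv C\big)+O(x^2).
\end{equation}

\emph{The null frame.} On $\scri$ we have $\tilde g=2\,dt\,dy+\sigma$,
which gives the two vectors in \eqref{eq:frame0}. There
$\tilde\ell=-\tilde\nabla(t-f)+\frac12|Df|^2n$. On vectors tangent to
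$\scri$, $\Hess t=\frac12\partial_y\tilde g=\frac12C$ and $\Hess f=D^2f$.
Therefore
\[
\tilde\chi_\ell=D^2f-\tfrac12C_f+O(x)
=-\tfrac12S+\tfrac12(\Delta f)\sigma+O(x),
\]
and \eqref{eq:conf} gives $\theta_\ell=2+xv\Delta f+O(x^2)$.

The normal vector $2\tilde\nabla(y-xv)$ has squared length $O(x^2)$. Its
products with $n$ and $\tilde\ell$ are $O(x^2)$ and $-2+O(x)$. It thus
equals $(1+O(x))\tilde k+O(x^2)\tilde\ell$. Consequently $\tilde k(y)$ and
$\tilde k(y-xv)$ are $O(x^2)$, and
\[
\tilde\theta_k=2\tr_{\tilde h}\Hess(y-xv)+O(x^2)=-2x\Delta v+O(x^2).
\]
Now \eqref{eq:conf} gives $\theta_k=O(x^2)$.

\emph{The form $\alpha$.} Differentiating $\tilde g(\tilde\ell,n)=-1$ along
the graph gives
\[
s=\tilde\chi_\ell(\cdot,n^\top)+\Hess y(\cdot,\tilde\ell),\qquad
n^\top=xDv+O(x^2).
\]
By \eqref{eq:hess},
$2\Hess y(\cdot,\tilde\ell)=xv\big(\dot C(Df)+\dv C-2\,df\big)+O(x^2)$.
Hence
\[
s=\tfrac x2\big(-S(Dv)+\Delta f\,dv+v\dv C_f-2v\,df\big)+O(x^2).
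\]
Subtract this from $d\log\theta_\ell=\frac x2\,d(v\Delta f)+O(x^2)$ and use
\eqref{eq:chain}. We get $\alpha=\frac x2(S(Dv)-v\dv S)+O(x^2)$, which is
\eqref{eq:alpha}. It follows that
\begin{equation}\label{eq:divalpha}
\dv_h\alpha\,d\mu=\tfrac x2\big(S\cdot D^2v-v\dv\dv S\big)\,d\sigma+O(x^2).
\end{equation}

\emph{The mass aspect.} We have
$K\,d\mu=(\tilde K+\Delta_{\tilde h}\log y)\,d\tilde\mu$. Moreover,
$\tr_{\tilde h}\Hess y$ is the sum of $\Delta_{\tilde h}y$ and the
$\tilde g$-expansion along $n^\perp$. Together with \eqref{eq:conf}, these
give
\begin{equation}\label{eq:gauss}
\big(K-\tfrac14|\vec H|^2\big)\,d\mu
=\Big(\tilde K+\tfrac14\tilde\theta_\ell\tilde\theta_k
+\frac{\tr_{\tilde h}\Hess y}y-\frac{\tilde g(n,n)}{y^2}\Big)\,d\tilde\mu .
\end{equation}
The first variation of the curvature form at $\sigma$ in the direction $u$
is $\frac12(\dv\dv u-\Delta\tr u)\,d\sigma$. By \eqref{eq:htilde}, up to
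$O(x^2)$,
\begin{align*}
\tilde K\,d\tilde\mu/d\sigma
&=1+x\big(\tfrac12v\dv\dv C_f+\dv C_f\cdot Dv+\tfrac12C_f\cdot D^2v\big)\\
&\qquad+x\big(\Delta f\Delta v-D^2f\cdot D^2v-Df\cdot Dv\big),\\
\tfrac14\tilde\theta_\ell\tilde\theta_k&=-\tfrac x2\,\Delta f\Delta v,\\
y^{-2}\tilde g(n,n)\,d\tilde\mu/d\sigma&=1+x(Df\cdot Dv-2v\,\mathsf m).
\end{align*}
Insert these and \eqref{eq:trhess} into \eqref{eq:gauss}. The terms
containing $Dv$ cancel, and
\[
\big(K-\tfrac14|\vec H|^2\big)\,d\mu
=x\big(2v\,\mathsf m_f+\tfrac12S\cdot D^2v\big)\,d\sigma+O(x^2).
\]
Subtracting \eqref{eq:divalpha} proves \eqref{eq:aspect}.
\end{proof}

\end{document}
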